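\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\nx}{\operatorname{next}}
\newcommand{\pol}[2]{\binom{#1}{#2}}

\begin{document}
\title[PFA and polarized partitions]{The Proper Forcing Axiom and polarized partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The polarized partition relation $\pol{\omega_2}{\omega_1}\to\pol{\omega_1}{\omega_1}_2$ of Erd\H{o}s, Hajnal and Rado can fail (Prikry), and it can hold if a huge cardinal is consistent (Laver). We show that the Proper Forcing Axiom (PFA) decides it. Under PFA there is a coloring of $\omega_2\times\omega_1$ with $\omega_1$ colors which takes every color on every rectangle with uncountable sides.

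The main step is that PFA refutes Galvin's property: there are $\omega_2$ clubs in $\omega_1$ such that the intersection of any uncountably many of them has order type at most $\omega+1$. Both results use PFA only for posets of size $\omega_1$. Finally, we observe that under Martin's Maximum the bound $\omega+1$ is best possible, and that neither side of the rectangle can be made countable.
\end{abstract}

\maketitle

\section{Introduction}

The relation
\begin{equation}\label{eq_main}
\pol{\omega_2}{\omega_1}\to\pol{\omega_1}{\omega_1}_2
\end{equation}
says that every $c:\omega_2\times\omega_1\to 2$ is constant on some $X\times Y$ with $X$ and $Y$ uncountable. It goes back to Erd\H{o}s, Hajnal and Rado~\cite{EHR}, who could not decide it from GCH. Prikry~\cite{Prikry} showed that it can fail, even if $X$ is only required to be infinite. Starting from a huge cardinal, Laver~\cite{Laver} built a model with a very strongly saturated ideal on $\omega_1$, in which (\ref{eq_main}) holds even for countably many colors.

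Strong forcing axioms prove several approximations to (\ref{eq_main}). Martin's Axiom gives homogeneous rectangles in which one side, chosen in advance, is uncountable and the other is infinite; so it rules out colorings like Prikry's. Martin's Maximum (MM) implies that the nonstationary ideal on $\omega_1$ is saturated and that Chang's Conjecture holds~\cite{FMS}, and by Todorcevic~\cite{Tod} the latter gives infinite homogeneous rectangles for countably many colors. To our knowledge it has remained open whether PFA or MM decides (\ref{eq_main}) itself.

The situation is similar for \emph{Galvin's property}, which says that among any $\omega_2$ clubs in $\omega_1$ there are $\omega_1$ whose intersection is a club. Galvin derived this from CH (see \cite{BHM}), and Abraham and Shelah~\cite{AS} forced its failure. Garti~\cite{Garti} showed that it is consistent with Martin's Axiom, and that PFA refutes the stronger variant which asks for a subfamily of size $\omega_2$. The result closest to ours is due to Garti, Hayut, Horowitz and Magidor~\cite[Theorem 2.12]{GHHM}: Galvin's property fails in Baumgartner's model of PFA, as witnessed by generic clubs added along the iteration. This is a theorem about a particular model, and does not say whether the axiom decides the property.

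We show that PFA refutes both statements. Let $PFA(\omega_1)$ denote the Proper Forcing Axiom for posets of size $\omega_1$.

\begin{theorem}\label{thm_polarized}
Assume $PFA(\omega_1)$. Then there is a function $c:\omega_2\times\omega_1\to\omega_1$ such that $c[X\times Y]=\omega_1$ for all uncountable $X\subseteq\omega_2$ and $Y\subseteq\omega_1$. In particular, PFA and MM each imply
\[
\pol{\omega_2}{\omega_1}\nrightarrow\pol{\omega_1}{\omega_1}_2 .
\]
\end{theorem}

Theorem \ref{thm_polarized} is the combination of the next two theorems. The forcing axiom is used only in the first.

\begin{theorem}\label{thm_Galvin}
Assume $PFA(\omega_1)$. Then there is a sequence $\langle C_\xi \mid \xi<\omega_2\rangle$ of clubs in $\omega_1$ such that $\bigcap_{\xi\in X}C_\xi$ has order type at most $\omega+1$ for every uncountable $X\subseteq\omega_2$. In particular, Galvin's property fails.
\end{theorem}

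\begin{theorem}\label{thm_ZFC}
(ZFC) If Galvin's property fails, then there is a function $c$ as in Theorem \ref{thm_polarized}. Hence (\ref{eq_main}) implies Galvin's property.
\end{theorem}

The clubs of Theorem \ref{thm_Galvin} are chosen one at a time. We cannot simply diagonalize against the sets $X$, since by the time a bookkeeping function lists a set of size $\omega_1$, all the clubs indexed by it may have been chosen. Instead we isolate a property of \emph{pairs} of clubs, which we call divergence (Definition \ref{def_divergent}). It implies the conclusion of the theorem, and it trivially survives limit stages. It is also what makes the poset for adding the next club proper.

Theorem \ref{thm_Galvin} determines the cofinal type of the club filter:

\begin{corollary}\label{cor_Tukey}
Assume PFA. Then the set of clubs in $\omega_1$, ordered by reverse inclusion, is Tukey equivalent to $([\omega_2]^{\le\omega},\subseteq)$.
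\end{corollary}

Finally, the conclusions of Theorems \ref{thm_polarized} and \ref{thm_Galvin} cannot be improved in the obvious ways. The following limitations come from standard arguments, and we claim no novelty for them.

\begin{theorem}\label{thm_sharp}
Assume $MA_{\omega_1}$.
\begin{enumerate}
\item\label{item_rect} Every $c:\omega_2\times\omega_1\to2$ is constant on some $X\times Y$ with $X$ infinite and $Y$ uncountable, and on some $X\times Y$ with $X$ uncountable and $Y$ infinite.
\item\label{item_clubs} If Chang's Conjecture also holds (for example, under MM), then for every sequence $\langle C_\xi\mid\xi<\omega_2\rangle$ of clubs in $\omega_1$ there is an uncountable $X\subseteq\omega_2$ such that $\bigcap_{\xi\in X}C_\xi$ has order type at least $\omega+1$.
\end{enumerate}
\end{theorem}

Section \ref{sec_prelim} fixes notation (\ref{sub_clubs}), recalls the forcing axioms we use (\ref{sub_FA}), and states a theorem of Moore (\ref{sub_Moore}) which is needed only for Theorem \ref{thm_ZFC}. Section \ref{sec_divergent} proves two ZFC lemmas about divergent sequences. Theorem \ref{thm_Galvin} and Corollary \ref{cor_Tukey} are proved in Section \ref{sec_Galvin}, Theorems \ref{thm_ZFC} and \ref{thm_polarized} in Section \ref{sec_polarized}, and Theorem \ref{thm_sharp} in Section \ref{sec_sharp}. Section \ref{sec_questions} lists some questions.

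\section{Preliminaries}\label{sec_prelim}

\subsection{Clubs and Galvin's property}\label{sub_clubs}

\emph{Club} always means closed unbounded subset of $\omega_1$. An ordinal $\delta<\omega_1$ is a \emph{limit point} of $A\subseteq\omega_1$ iff $\delta=\sup(A\cap\delta)>0$. For a club $C$ and $\alpha<\omega_1$ set
\[
\nx(C,\alpha):=\min\big(C\setminus(\alpha+1)\big).
\]
We use Galvin's property in its indexed form: for every sequence $\langle C_\xi\mid\xi<\omega_2\rangle$ of clubs there is an uncountable $X\subseteq\omega_2$ such that $\bigcap_{\xi\in X}C_\xi$ is a club.\footnote{This is equivalent to the form in the introduction, since a sequence with fewer than $\omega_2$ distinct terms repeats some term uncountably often.}

If $a$ is a finite set of ordinals, $a(0)<a(1)<\cdots$ lists its elements. A map between directed sets is \emph{Tukey} iff it sends unbounded sets to unbounded sets. Two directed sets are \emph{Tukey equivalent} iff there are Tukey maps in both directions.

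\subsection{Forcing axioms and Chang's Conjecture}\label{sub_FA}

$PFA(\omega_1)$ says that for every proper poset $\mathbb{P}$ of size at most $\omega_1$, and any $\omega_1$ dense subsets of $\mathbb{P}$, some filter meets them all. It follows from PFA, and hence from MM. We will also use the following familiar consequence of $MA_{\omega_1}$.

\begin{fact}\label{fact_MA}
Assume $MA_{\omega_1}$. Let $\langle A_i\mid i<\omega_1\rangle$ be subsets of a countable set, any finitely many of which have infinite intersection. Then some infinite set is contained in $A_i$ for uncountably many $i$.
\end{fact}
\begin{proof}
Since $\mathfrak{p}>\omega_1$, there is a countably infinite $A$ such that each $A\setminus A_i$ is finite. For uncountably many $i$ this difference is the same finite set $u$, and $A\setminus u$ is as required.
\end{proof}

Chang's Conjecture is used in the following form: for every sufficiently large regular $\theta$ and every $z\in H_\theta$, there is an $N\prec H_\theta$ such that $z\in N$, $|N\cap\omega_2|=\omega_1$ and $N\cap\omega_1\in\omega_1$.

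\subsection{Moore's coloring}\label{sub_Moore}

The next theorem of ZFC is usually written $\omega_1\nrightarrow[\omega_1;\omega_1]^2_{\omega_1}$.

\begin{theorem}[Moore~\cite{Moore}]\label{thm_Moore}
There is a function $o:[\omega_1]^2\to\omega_1$ such that for all uncountable $A,B\subseteq\omega_1$ and every $\nu<\omega_1$, there are $\alpha\in A$ and $\beta\in B$ with $\alpha<\beta$ and $o(\alpha,\beta)=\nu$.
\end{theorem}

\section{Divergent sequences of clubs}\label{sec_divergent}

In this section we work in ZFC.

\begin{definition}\label{def_divergent}
A sequence $\langle C_\xi\mid\xi<\gamma\rangle$ of clubs is \emph{divergent} iff for all $\xi<\eta<\gamma$ and every limit point $\delta$ of $C_\xi\cap C_\eta$,
\[
\nx(C_\xi,\delta)<\nx(C_\eta,\delta).
\]
\end{definition}

Note that $\delta$ must be a limit point of the \emph{intersection}. Nothing is required at a common limit point of the two clubs below which they are eventually disjoint.

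\begin{lemma}\label{lem_intersection}
If $\langle C_\xi\mid\xi<\gamma\rangle$ is divergent and $X\subseteq\gamma$ is uncountable, then $\bigcap_{\xi\in X}C_\xi$ has order type at most $\omega+1$.
\end{lemma}
\begin{proof}
Let $E$ be the intersection. We may assume that $E$ is infinite; let $\delta$ be the supremum of its first $\omega$ elements. Then $\delta$ is a limit point of $C_\xi\cap C_\eta$ for all $\xi,\eta\in X$. So the ordinals $\nx(C_\xi,\delta)$, for $\xi\in X$, are pairwise distinct, and therefore unbounded in $\omega_1$. An element of $E$ above $\delta$ would bound them. Hence $E\subseteq\delta+1$.
\end{proof}

The second lemma is the reason that divergent sequences can be extended. Its use of an ultrafilter to fix a coordinate is borrowed from the proof by Baumgartner, Malitz and Reinhardt~\cite{BMR} that the poset for specializing an Aronszajn tree is ccc.

\begin{lemma}\label{lem_avoid}
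Let $\langle C_\xi\mid\xi<\gamma\rangle$ be divergent, let $k<\omega$ and $1\le m<\omega$, and let $\mathcal{A}$ be an uncountable family of pairwise disjoint $m$-element subsets of $\omega_1$. Then there are countable sets $\mathcal{B}\subseteq\mathcal{A}$ and $Z\subseteq\gamma$ with the following property: for every $F\subseteq\gamma\setminus Z$ of size at most $k$, some member of $\mathcal{B}$ is disjoint from $\bigcup_{\xi\in F}C_\xi$.
\end{lemma}
\begin{proof}
We argue by induction on $k$, for all $\mathcal{A}$ simultaneously. For $k=0$ take $Z=\emptyset$ and let $\mathcal{B}$ consist of any one member of $\mathcal{A}$.

Assume the lemma for $k$. Each countable ordinal meets only countably many members of $\mathcal{A}$, so we can choose $a_n\in\mathcal{A}$ for $n<\omega$ with $\max a_n<\min a_{n+1}$. Let $\delta:=\sup_n\max a_n$. Apply the induction hypothesis to the uncountable family $\{a\in\mathcal{A}\mid\min a>\delta\}$, obtaining $\mathcal{B}'$ and $Z'$. Fix $\varepsilon<\omega_1$ such that every member of $\mathcal{B}'$ is contained in the interval $(\delta,\varepsilon]$.

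Let $U$ be a nonprincipal ultrafilter on $\omega$, and for $i<m$ set
\[
T_i:=\big\{\xi<\gamma \ \big|\ \{n\mid a_n(i)\in C_\xi\}\in U\big\}.
\]
If $\xi,\eta\in T_i$, then $a_n(i)\in C_\xi\cap C_\eta$ for infinitely many $n$, so $\delta$ is a limit point of $C_\xi\cap C_\eta$. By divergence, $\xi\mapsto\nx(C_\xi,\delta)$ is one-to-one on $T_i$. It follows that
\[
Z_i:=\{\xi\in T_i\mid\nx(C_\xi,\delta)\le\varepsilon\}
\]
is countable. Set
\[
\mathcal{B}:=\{a_n\mid n<\omega\}\cup\mathcal{B}'
\qquad\text{and}\qquad
Z:=Z'\cup\bigcup_{i<m}Z_i .
\]

Let $F\subseteq\gamma\setminus Z$ have size at most $k+1$. If some $a_n$ is disjoint from $\bigcup_{\xi\in F}C_\xi$, we are done. Otherwise the finitely many sets $\{n\mid a_n(i)\in C_\xi\}$, for $\xi\in F$ and $i<m$, cover $\omega$. One of them is in $U$, so there are $i<m$ and $\xi^*\in F\cap T_i$. Since $\xi^*\notin Z_i$, the club $C_{\xi^*}$ misses $(\delta,\varepsilon]$, and so it misses every member of $\mathcal{B}'$. By the choice of $\mathcal{B}'$ and $Z'$, some $a\in\mathcal{B}'$ is disjoint from $C_\xi$ for all $\xi\in F\setminus\{\xi^*\}$. This $a$ is as required.
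\end{proof}

\section{PFA and Galvin's property}\label{sec_Galvin}

In this section we prove Theorem \ref{thm_Galvin} and Corollary \ref{cor_Tukey}.

\subsection{Proof of Theorem \ref{thm_Galvin}}

By Lemma \ref{lem_intersection} it suffices to prove:

\begin{theorem}\label{thm_divergent}
Assume $PFA(\omega_1)$. Then there is a divergent sequence of clubs of length $\omega_2$.
\end{theorem}

The successor step of the construction rests on the next lemma. Its poset is Baumgartner's forcing for adding a club with finite conditions~\cite{Baum}, together with finitely many promises to stay out of given sets. Such posets are a standard tool against club guessing; see Asper\'o and Mota~\cite[Proposition 5.7]{AM}, where the sets to be avoided have bounded order type. Our sets need not have bounded order type, and Lemma \ref{lem_avoid} takes the place of that assumption.

\begin{lemma}\label{lem_club}
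Assume $PFA(\omega_1)$. Let $\gamma<\omega_2$, let $\langle C_\xi\mid\xi<\gamma\rangle$ be divergent, and let $e:\gamma\to\omega_1$. Then there is a club $C$ such that $C\cap C_\xi\cap e(\xi)$ is finite for every $\xi<\gamma$.
\end{lemma}
\begin{proof}
Set $E_\xi:=C_\xi\cap e(\xi)$. Let $\mathbb{P}$ be the set of triples $p=(x_p,\mathcal{I}_p,F_p)$ such that:
\begin{itemize}
\item $x_p$ is a finite subset of $\omega_1$;
\item $\mathcal{I}_p$ is a finite set of intervals $(\alpha,\beta]$ with $\alpha<\beta<\omega_1$, each disjoint from $x_p$;
\item $F_p$ is a finite subset of $\gamma$.
\end{itemize}
Let $q\le p$ iff $x_q\supseteq x_p$, $\mathcal{I}_q\supseteq\mathcal{I}_p$, $F_q\supseteq F_p$, and
\[
(x_q\setminus x_p)\cap E_\xi=\emptyset\quad\text{for every }\xi\in F_p.
\]
This is a poset of size $\omega_1$.

\begin{claim}\label{clm_proper}
$\mathbb{P}$ is proper.
\end{claim}
\begin{proof}[Proof of Claim \ref{clm_proper}]
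Let $\theta$ be a large regular cardinal, and let $M\prec H_\theta$ be countable and contain $\mathbb{P}$, $e$ and $\langle C_\xi\mid\xi<\gamma\rangle$. Set $\delta:=M\cap\omega_1$. Then
\begin{equation}\label{eq_small}
E_\xi\subseteq\delta\quad\text{for every }\xi\in M\cap\gamma .
\end{equation}
Given $p\in\mathbb{P}\cap M$, set $q:=(x_p\cup\{\delta\},\mathcal{I}_p,F_p)$. The intervals of $p$ lie below $\delta$, so $q$ is a condition, and $q\le p$ by (\ref{eq_small}). We show that $q$ is $(M,\mathbb{P})$-generic. Let $D\in M$ be dense and let $r\le q$. Extending $r$, we may assume that $r\in D$. We must find a member of $D\cap M$ compatible with $r$.

Since $\delta\in x_r$, no interval of $r$ contains $\delta$. So each interval of $r$ either belongs to $M$ or lies entirely above $\delta$. Set
\[
\bar r:=(x_r\cap\delta,\ \mathcal{I}_r\cap M,\ F_r\cap M).
\]
Then $\bar r\in\mathbb{P}\cap M$, and $r\le\bar r$ by (\ref{eq_small}). Let $m:=|x_r\setminus\delta|\ge1$ and $k:=|F_r\setminus M|$. The family
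\[
\mathcal{S}:=\{x_s\setminus x_{\bar r}\mid s\in D,\ s\le\bar r,\ |x_s\setminus x_{\bar r}|=m\}
\]
belongs to $M$ and has $x_r\setminus\delta$ as a member. So for every $\nu<\delta$ it has a member with minimum above $\nu$, and by elementarity this is true for every $\nu<\omega_1$. Hence $\mathcal{S}$ has an uncountable pairwise disjoint subfamily $\mathcal{A}\in M$.

Apply Lemma \ref{lem_avoid} to $\mathcal{A}$ and $k$. By elementarity we may take $\mathcal{B}$ and $Z$ in $M$; being countable, they are subsets of $M$. In particular $F_r\setminus M$ is disjoint from $Z$. So there is an $a\in\mathcal{S}\cap M$ such that
\begin{equation}\label{eq_avoid}
a\cap C_\xi=\emptyset\quad\text{for every }\xi\in F_r\setminus M .
\end{equation}
Choose $s\in D\cap M$ with $s\le\bar r$ and $x_s\setminus x_{\bar r}=a$, and set
\[
t:=(x_r\cup a,\ \mathcal{I}_r\cup\mathcal{I}_s,\ F_r\cup F_s).
\]

First, $t$ is a condition. An interval in $\mathcal{I}_s$ misses $x_s=(x_r\cap\delta)\cup a$, and it misses $x_r\setminus\delta$ because it lies below $\delta$. An interval in $\mathcal{I}_r\setminus\mathcal{I}_s$ misses $x_r$. It is not in $M$, so it lies above $\delta$ and also misses $a$.

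Next, $t\le s$. Indeed $x_t\setminus x_s=x_r\setminus\delta$ and $F_s\subseteq M$, so (\ref{eq_small}) applies.

Finally, $t\le r$. Here $x_t\setminus x_r=a$. This set misses $E_\xi$ for $\xi\in F_r\cap M$ because $s\le\bar r$, and for $\xi\in F_r\setminus M$ by (\ref{eq_avoid}). So $s$ is compatible with $r$.
\end{proof}

The following $\omega_1$ sets are dense in $\mathbb{P}$:
\begin{enumerate}
\item\label{d_promise} for $\xi<\gamma$, the set of $p$ with $\xi\in F_p$;
\item\label{d_unbounded} for $\nu<\omega_1$, the set of $p$ with $x_p\not\subseteq\nu$;
\item\label{d_closed} for each nonzero limit ordinal $\beta<\omega_1$, the set of $p$ such that either $\beta\in x_p$, or $(\alpha,\beta]\in\mathcal{I}_p$ for some $\alpha<\beta$.
\end{enumerate}
For (\ref{d_promise}) this is clear. For (\ref{d_unbounded}), add to $x_p$ an ordinal above $\nu$, above all the intervals of $p$, and above $e(\xi)$ for all $\xi\in F_p$. For (\ref{d_closed}), if $\beta\notin x_p$, add to $\mathcal{I}_p$ the interval $(\alpha,\beta]$, where $\alpha=\max((x_p\cap\beta)\cup\{0\})$.

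Let $G$ be a filter meeting these sets, and let $C:=\bigcup_{p\in G}x_p$. By (\ref{d_unbounded}), $C$ is unbounded. Any two members of $G$ are compatible, so $C$ misses every interval that occurs in a member of $G$. By (\ref{d_closed}) it follows that $C$ is closed. Given $\xi<\gamma$, pick $p\in G$ with $\xi\in F_p$. Every $q\in G$ has a common extension with $p$, so $x_q\cap E_\xi\subseteq x_p$. Thus $C\cap E_\xi\subseteq x_p$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_divergent}]
We choose $C_\gamma$ by recursion on $\gamma<\omega_2$. Divergence is a property of pairs, so nothing needs to be checked at limit stages. Suppose that $\langle C_\xi\mid\xi<\gamma\rangle$ is divergent. Fix an injection $e:\gamma\to\omega_1$, and let $C$ be given by Lemma \ref{lem_club}. For $\delta<\omega_1$ set
\[
f(\delta):=\sup\{\nx(C_\xi,\delta)\mid\xi<\gamma\text{ and }e(\xi)<\delta\}.
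\]
Since $e$ is injective, $f(\delta)<\omega_1$. Let $C_\gamma$ be the club of those $\varepsilon\in C$ such that $f(\delta)<\varepsilon$ for all $\delta<\varepsilon$.

Suppose $\xi<\gamma$ and $\delta$ is a limit point of $C_\xi\cap C_\gamma$. Then $C\cap C_\xi\cap\delta$ is infinite while $C\cap C_\xi\cap e(\xi)$ is finite, so $e(\xi)<\delta$. Therefore
\[
\nx(C_\xi,\delta)\le f(\delta)<\nx(C_\gamma,\delta).
\]
So $\langle C_\xi\mid\xi\le\gamma\rangle$ is divergent.
\end{proof}

This completes the proof of Theorem \ref{thm_Galvin}. A divergent sequence remains divergent in every outer model with the same $\omega_1$. So by Lemma \ref{lem_intersection}, no $\omega_1$-preserving forcing adds a club contained in uncountably many of the $C_\xi$.

\subsection{Proof of Corollary \ref{cor_Tukey}}

A subset of $[\omega_2]^{\le\omega}$ is unbounded iff its union is uncountable. Let $\langle C_\xi\mid\xi<\omega_2\rangle$ be as in Theorem \ref{thm_Galvin}. No club is contained in $C_\xi$ for uncountably many $\xi$, so the map $z\mapsto\bigcap_{\xi\in z}C_\xi$ (with $\emptyset\mapsto\omega_1$) is Tukey.

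For the other direction, PFA implies $2^{\omega_1}=\omega_2$ (see \cite{Jech}). So there is an injection $g$ from the set of clubs into $\omega_2$. An unbounded family of clubs is uncountable, and hence $C\mapsto\{g(C)\}$ is Tukey. \qed

\section{Galvin's property and polarized partitions}\label{sec_polarized}

In this section we prove Theorem \ref{thm_ZFC}. Together with Theorem \ref{thm_Galvin}, it gives Theorem \ref{thm_polarized}.

Let $\langle C_\xi\mid\xi<\omega_2\rangle$ witness the failure of Galvin's property, and let $o$ be as in Theorem \ref{thm_Moore}. Define $c:\omega_2\times\omega_1\to\omega_1$ by
\[
c(\xi,\alpha):=o\big(\alpha,\nx(C_\xi,\alpha)\big).
\]
Fix uncountable sets $X\subseteq\omega_2$ and $Y\subseteq\omega_1$, and a color $\nu<\omega_1$. For $\alpha<\omega_1$ set
\[
B_\alpha:=\{\nx(C_\xi,\alpha)\mid\xi\in X\}.
\]

We first check that some $B_\alpha$ is uncountable. If not, there are club many nonzero limit ordinals $\delta$ such that $B_\alpha\subseteq\delta$ for all $\alpha<\delta$. Such a $\delta$ is a limit point of $C_\xi$, and so a member of $C_\xi$, for every $\xi\in X$. Then $\bigcap_{\xi\in X}C_\xi$ is a club, contrary to the choice of the sequence.

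Fix $\alpha_0$ such that $B_{\alpha_0}$ is uncountable. By Theorem \ref{thm_Moore} there are $\alpha\in Y\setminus\alpha_0$ and $\beta\in B_{\alpha_0}$ with $\alpha<\beta$ and $o(\alpha,\beta)=\nu$. Choose $\xi\in X$ with $\nx(C_\xi,\alpha_0)=\beta$. Since $\alpha_0\le\alpha<\beta$, we also have $\nx(C_\xi,\alpha)=\beta$. Hence $c(\xi,\alpha)=\nu$, and we have shown that $c[X\times Y]=\omega_1$.

Identifying all the nonzero colors of $c$ gives a counterexample to (\ref{eq_main}). \qed

\section{Optimality under Martin's Maximum}\label{sec_sharp}

Now we prove Theorem \ref{thm_sharp}.

Part (\ref{item_rect}): By restricting $c$ to $\omega\times\omega_1$ or to $\omega_1\times\omega$, it is enough to find an infinite-by-uncountable homogeneous rectangle for a given $d:\omega\times\omega_1\to2$. Let $U$ be a nonprincipal ultrafilter on $\omega$. There is an $i<2$ such that $A_\alpha:=\{n\mid d(n,\alpha)=i\}$ belongs to $U$ for uncountably many $\alpha$. Apply Fact \ref{fact_MA} to these sets.

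Part (\ref{item_clubs}): By Chang's Conjecture, take $N\prec H_\theta$ containing $\langle C_\xi\mid\xi<\omega_2\rangle$ such that $|N\cap\omega_2|=\omega_1$ and $\delta:=N\cap\omega_1$ is countable. For every finite nonempty $F\subseteq N\cap\omega_2$, the club $\bigcap_{\xi\in F}C_\xi$ belongs to $N$, and so it is unbounded in $\delta$. By Fact \ref{fact_MA}, applied to the sets $C_\xi\cap\delta$, there is an uncountable $X\subseteq N\cap\omega_2$ such that $\bigcap_{\xi\in X}C_\xi$ is infinite. This intersection is closed in $\omega_1$, so its order type is at least $\omega+1$. \qed

\section{Questions}\label{sec_questions}

Galvin's property is consistent with Martin's Axiom~\cite{Garti}, so Martin's Axiom cannot replace $PFA(\omega_1)$ in Theorem \ref{thm_Galvin}. We do not know whether it can do so in Theorem \ref{thm_polarized}.

\begin{question}
Is $\pol{\omega_2}{\omega_1}\to\pol{\omega_1}{\omega_1}_2$ consistent with $MA_{\omega_1}$?
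\end{question}

The recursion in Theorem \ref{thm_divergent} stops at $\omega_2$, because each step handles only $\omega_1$ earlier clubs. This loses nothing under PFA, where there are only $\omega_2$ clubs, but it leaves open:

\begin{question}
Assume $PFA(\omega_1)$ and $2^{\omega}>\omega_2$. Must there be $\omega_3$ clubs, no uncountably many of which have club intersection?
\end{question}

\end{document}
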